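\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill{\bf Q.E.D.}\bigskip}
\newcommand{\fA}{\mathfrak A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\bu}{\mathbf u}
\newcommand{\bd}{\mathbf d}
\newcommand{\ph}{\operatorname{ph}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}
\title{\bf The orbit method for compact quantum symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The point of departure of this paper is a theorem of Lu \cite{lu}. A {\bf Poisson homogeneous space} is a Poisson manifold with a transitive Poisson action of a Poisson Lie group. Drinfeld \cite{dr} encodes such a space in a Lagrangian subalgebra of the double, and Lu shows that its symplectic leaves are the projections of the orbits of that subalgebra. One reason for wanting the leaves is that these spaces are classical limits of quantum homogeneous spaces. The {\bf orbit method} predicts one irreducible representation of the quantum space for each leaf.

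\bigskip
Let $U$ be a simply connected compact semisimple group with its standard Poisson structure. For $U$ itself the prediction is Soibelman's theorem \cite{so}. For quotients of $U$ by Poisson subgroups, such as flag manifolds with the Bruhat Poisson structure, it is proved in \cite{sd,nt}. The other basic family consists of the {\bf symmetric spaces} $X=U^\Theta\backslash U$. Their Poisson structures are studied in \cite{el,fl}, and their leaves are governed by the orbits of a real form on the flag manifold. They are quantized by Letzter's coideal subalgebras \cite{le}, and De Commer and Matassa \cite{dm} construct their quantized function algebras from the $K$-matrices of Balagovi\'c and Kolb \cite{bk}.

Soibelman's representations become reducible on these algebras. As far as we know, the irreducible representations have been classified only in special cases. These include quantum spheres \cite{po,hl} and the reflection equation algebra of $GL_N$, treated in \cite{dmo} and its sequels. Highest weight representations in general type are studied in \cite{dc}.

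\bigskip
Our purpose is to prove the orbit method for the quantum symmetric spaces of \cite{dm}, in every type and for every $0<q<1$. Realize $X$ in $U$ by the Cartan embedding, and let $T$ be the maximal torus. Each leaf of $X$ contains exactly one point of the normalizer $N_U(T)$. To an irreducible representation of the quantum space we attach a point of $N_U(T)$, its {\bf label}, by taking the phases of certain quantum minors. Theorem \ref{main} states that {\em the label is a $T$-equivariant bijection from the irreducible representations onto $X\cap N_U(T)$, and hence onto the symplectic leaves of $X$}.

\bigskip
As an application, we construct every irreducible representation from the counit by an explicit sequence of rank one steps. We also find that the $T$-orbits of irreducible representations correspond to the orbits of the real form on the flag manifold. We do not determine the topology of the spectrum. The orbit method for complex quantum groups \cite{ya} and the theory at roots of unity \cite{sz} are different problems and are not used.

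\bigskip
The proof lifts to representations the rank one moves between orbits of Matsuki \cite{ma} and Richardson and Springer \cite{rs}. The use of $q$-commuting minors goes back to Soibelman \cite{so} and Joseph \cite{jo}, and our label is an analogue, in general type, of the shape of \cite{dmo}. The new steps are in Sections \ref{rankone} and \ref{proof}. They require no classification of unitary highest weight modules and no case-by-case check.

\section{Poisson symmetric spaces}
\label{poisson}

This section contains the classical facts that we need. Let $G=UAN$ be the complexification of $U$, with Borel subgroup $B=TAN$, Weyl group $W$, weight lattice $P$ and Weyl vector $\rho$. The double of the Lie bialgebra of $U$ is the real Lie algebra $\mathfrak g$. Let $g\mapsto g^*$ be the antiholomorphic anti-automorphism of $G$ that inverts $U$. Fix a diagram automorphism $\tau$ with $\tau^2=1$, and let $G$ act on itself from the right by
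\[ y\cdot g=\tau(g)^*\,y\,g. \]
For $x\in U$ put $\Theta_x=\tau\circ\Ad_x$, so that $\Theta_{x\cdot u}=\Ad_u^{-1}\Theta_x\Ad_u$. We call $x$ {\bf symmetric} if $\Theta_x^2=1$, that is, if $\tau(x)x$ is central. Every involution of $U$ is of the form $\Theta_x$ for some $\tau$.

For symmetric $x$, the orbit $X=x\cdot U$ is the symmetric space $U^{\Theta_x}\backslash U$. The stabilizer $G_x$ is a connected real form of $G$, and its Lie algebra is Lagrangian in $\mathfrak g$. These Lagrangian subalgebras make $X$ a Poisson homogeneous space \cite{dr,el,fl}. Put $\cN=X\cap N_U(T)$, and write $[n]=n\cdot T$.

\begin{prop}\label{leaves}
Each symplectic leaf of $X$ contains exactly one point of $\cN$. The classes $[n]$ correspond to the $G_x$-orbits on $G/B$.
\end{prop}

\pf By \cite[Theorem 7.2]{lu}, written for right actions, the leaves are the images of the $G_x$-orbits on $U=G/AN$. So they are the intersections of $X$ with the $AN$-orbits in $x\cdot G$. By \cite{ma}, each $G_x$-orbit on $G/B=U/T$ contains a point $uT$ such that $uTu^{-1}$ is $\Theta_x$-stable, which means $x\cdot u\in\cN$. Thus each leaf meets $\cN$. If $n$ and $n\cdot b$ lie in $\cN$, with $b\in AN$, they are equal by the Bruhat decomposition. \qed

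\noindent{\bf Coordinates.} For a module $V$, let $V^\tau$ be $V$ with the action twisted by $\tau$. Let $V_\lambda$ be the irreducible unitary module of highest weight $\lambda$. For an extremal weight $\gamma$ of $V_\lambda$ or $V_\lambda^\tau$, let $v_\gamma$ be the unit vector of that weight which is a positive multiple of the usual product of lowering operators applied to the highest weight vector.

We regard an element of $U$ as a map $V\to V^\tau$. If $n\in N_U(T)$, then $\Theta_n$ acts on $P$ by some $\theta\in W\tau$, and $nv_\lambda=n_\lambda v_{\theta\lambda}$ for dominant $\lambda$. The numbers $n_\lambda$ extend to a unitary character of $P$. Any $\theta$ and any unitary character come from a unique $n$.

\bigskip
\noindent{\bf Moves.} Assume $\theta^2=1$. Let $\alpha$ be a simple root, with reflection $s$ and fundamental weight $\omega$. Let $\dot s=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)\in SU(2)_\alpha$, and put $n'=\langle v_{\theta s\omega},nv_{s\omega}\rangle$. We call $\alpha$ an {\bf ascent} of $n$ if $\theta\alpha<0$. There are two kinds.

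1) If $\theta\alpha\ne-\alpha$, the ascent is {\bf complex}. The point $n^+=n\cdot\dot s$ has involution $s\theta s$, and $n^+_\omega=n'$.

2) If $\theta\alpha=-\alpha$, the ascent is {\bf real}. Then $n$ maps the doublet $(v_\omega,v_{s\omega})$ to the doublet $(v_{\theta s\omega},v_{\theta\omega})$ by an antidiagonal matrix with eigenvalues $\pm\zeta$, where $\zeta^2=n'n_\omega$. Diagonalizing it by $SU(2)_\alpha$ gives two points $n^\pm\in n\cdot U$ of $N_U(T)$. They have involution $s\theta$, and $n^\pm_\omega=\pm\zeta$ and $n^-=n^+\cdot\dot s$.

In both cases the coordinates at the other fundamental weights do not change, and the involution becomes shorter. The class $[n]$ is determined by $\alpha$ and either class $[n^\pm]$. Indeed, in the real case $T\cap SU(2)_\alpha$ changes $n_\omega$ arbitrarily and fixes the other coordinates. A point with no ascents has $\theta=\tau$ and is called {\bf open}.

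Let $n$ be symmetric. A root $\beta$ with $\theta\beta=\beta$ is {\bf compact} or {\bf noncompact} according as $\Theta_n$ is $1$ or $-1$ on $\mathfrak g_\beta$. A simple root $\alpha$ with $\theta\alpha>0$ is a {\bf descent} unless it is compact. An ascent of $n$ is a descent of $n^\pm$. If $n$ is open and $\alpha$ is noncompact, we call $[n]\mapsto[n\cdot\dot s]$ a {\bf flip}.

\begin{lem}\label{flips}
(1) Any two open classes in $\cN$ are joined by flips.

(2) If flips along a reduced word lead from an open class back to itself, the word is empty.
\end{lem}

\pf Let $n$ be open. The group $U^{\Theta_n}$ is connected, and the connected group $T^\tau$ is a maximal torus of it with centralizer $T$.

(1) If $n\cdot u$ is open, then $uT^\tau u^{-1}$ is another maximal torus of $U^{\Theta_n}$. So we may assume that $u$ normalizes $T^\tau$ and represents an element of $W^\tau$. This group is generated by the longest elements of the $\tau$-orbits of simple roots. For an orbit of two roots, or of one compact root, the generator is represented in $U^{\Theta_n}$, by the reflection of the fixed subgroup of $SU(2)\times SU(2)$, $SU(3)$ or $SU(2)$. It therefore fixes $[n]$. The remaining generators are flips. Apply this to one generator after another.

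(2) The product $w$ of the word is represented in $U^{\Theta_n}$, and the positive roots made negative by $w^{-1}$ are all noncompact for $n$. Every root of $U^{\Theta_n}$ is the restriction to $T^\tau$ of a root that is compact or is not fixed by $\tau$. Hence $w$ preserves the positive roots of $U^{\Theta_n}$. It is therefore trivial on $T^\tau$, and $w=1$. \qed

\section{Quantum groups and reflection matrices}
\label{quantum}

Fix $0<q<1$. General references are \cite{ks,jo}. We use the compact real form of $U_q(\mathfrak g)$, with $\Delta E_\alpha=E_\alpha\otimes1+K_\alpha\otimes E_\alpha$ and subalgebras $\cU^\pm$. Modules are finite dimensional and unitary, and we keep the notation $V_\lambda$, $V^\tau$, $v_\gamma$. The $R$-matrix satisfies $\cR^*=\cR_{21}$. On a tensor product of vectors of weights $\mu,\nu$ it acts as
\[ q^{-(\mu,\nu)}\Big(1+\sum_{\beta>0}\cR_\beta\Big),\qquad \cR_\beta\in\cU^+_\beta\otimes\cU^-_{-\beta}. \]
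The terms with $\beta\in\mathbb N\alpha$ give the $R$-matrix of the Levi subgroup $L=T\,SU(2)_\alpha$. Put $p=q^{(\alpha,\alpha)/2}$. On two doublets of $L$, this $R$-matrix is a positive multiple of
\begin{equation}\label{R}
p^{-1}(e_{11}\otimes e_{11}+e_{22}\otimes e_{22})+e_{11}\otimes e_{22}+e_{22}\otimes e_{11}+(p^{-1}-p)\,e_{12}\otimes e_{21}.
\end{equation}
The modules and $\cR$ can be written with real matrices that depend continuously on $q\in(0,1]$.

For $\theta\in W\tau$ put $\cD_\theta(\lambda)=\cU^-v_{\theta\lambda}\subset V_\lambda^\tau$, and give $W\tau$ the Bruhat order. One has $v_{\theta'\lambda}\in\cD_\theta(\lambda)$ if and only if $\theta W_\lambda\le\theta'W_\lambda$, where $W_\lambda$ is the stabilizer of $\lambda$. If $\theta^{-1}\alpha>0$, then $\cD_\theta(\lambda)$ is stable under $E_\alpha$.

\bigskip
\noindent{\bf Soibelman's representations.} Let $C(U_q)$ be the $C^*$-algebra of the compact quantum group, and $\bu_V$ the unitary corepresentation on $V$. The counit is bounded and the Haar state is faithful, here and for the quantum subgroup $L_q$. On a doublet, $SU_p(2)$ acts by $\left(\begin{smallmatrix}a&-pc^*\\c&a^*\end{smallmatrix}\right)$. Let $\sigma=\sigma_\alpha$ be the representation on $\ell^2=\ell^2(\mathbb N)$ given by
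\[ \sigma(a)e_k=(1-p^{2k})^{1/2}e_{k-1},\qquad\sigma(c)e_k=p^ke_k. \]
The counit factors through $\sigma$. Points $t\in T$ are characters. We write $*$ for the tensor product of representations, $\prec$ for weak containment, and $\phi*T$ for $\bigoplus_t\phi*t$. We use the following facts \cite{so,ks}.

(S1) The algebra $C(U_q)$ is of type I. Its irreducible representations are the $\sigma_{\alpha_1}*\dots*\sigma_{\alpha_l}*t$ for reduced words. The class of $\sigma_{\alpha_1}*\dots*\sigma_{\alpha_l}*T$ is unchanged by braid moves, and $t*\sigma\cong\sigma*s(t)$.

(S2) The irreducible representations of $C(L_q)$ are the $t$ and the $\sigma*t$. Every representation of $C(L_q)$ is weakly contained in $\sigma*T$. In particular $\sigma*\sigma\prec\sigma*T$.

We also use the following consequence of \cite[2.10.2]{di}.

(E) If $\mathfrak B$ is a $C^*$-subalgebra of $\mathfrak B_1\otimes\mathfrak B_2$ and $\mathfrak B_2$ is of type I, then each irreducible representation of $\mathfrak B$ is contained in the restriction of some $\phi_1\otimes\phi_2$ with both $\phi_i$ irreducible.

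\bigskip
\noindent{\bf Reflection matrices.} A {\bf quantum homogeneous space} is a unital $C^*$-algebra $\fA$ with an action $\delta:\fA\to\fA\otimes C(U_q)$ whose fixed points are the scalars. Let $\cA\subset\fA$ be the dense $*$-algebra of finite vectors. It is a $U_q(\mathfrak g)$-module, with action $\triangleright$. For representations $\pi$ of $\fA$ and $\phi$ of $C(U_q)$, put $\pi*\phi=(\pi\otimes\phi)\delta$.

\begin{dfn}\label{refl}{\em
A {\bf reflection matrix} for $\fA$ is a family of invertible elements $Z_V\in B(V,V^\tau)\otimes\cA$, natural in $V$, whose entries generate $\cA$ and which satisfy
\begin{align}
(\id\otimes\delta)Z_V&=\bu_{V^\tau}^*\,Z_V\,\bu_V,\label{Z1}\\
Z_{V\otimes V'}&=\cR^{-1}Z_1\,\cR\,Z_2,\label{Z2}\\
Z_V^*&=z_0\,Z_{V^\tau}\label{Z3}
\end{align}
for some central element $z_0$ of $U$.}
\end{dfn}

For $q=1$ this describes the inclusion $X\subset U$. We write $Z_{\xi,\eta}=\langle\xi,Z\eta\rangle$, and let an extremal weight $\gamma$ stand for $v_\gamma$ in this notation. If $\xi,\eta$ have weights $\gamma,\nu$, then $Z_{\xi,\eta}$ has weight $\nu-\gamma$.

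Let $\ell_V^\pm$ be the homomorphisms from the polynomial functions on $U_q$ to $B(V)$ that send $\bu_{V'}$ to $\cR^{-1}$ and to $\cR_{21}$ respectively. For $f\in\cA$ with $\delta f=\sum f_{(0)}\otimes f_{(1)}$, put $\Lambda_V^\pm(f)=\sum\ell_V^\pm(f_{(1)})\otimes f_{(0)}$. Then $\Lambda^+(f)^*=\Lambda^-(f^*)$. If $f$ has weight $\mu$, then $\Lambda^\pm(f)$ acts on a vector of weight $\nu$ as $q^{\pm(\nu,\mu)}f$, plus terms that raise (for $+$) or lower (for $-$) the weight of the vector.

\begin{lem}\label{inter}
For all $f\in\cA$ we have $Z_V\,\Lambda_V^+(f)=\Lambda_{V^\tau}^-(f)\,Z_V$.
\end{lem}

\pf Naturality with respect to the braiding turns (\ref{Z2}) into
\[ Z_1\,(\cR Z_2\cR^{-1})=(\cR_{21}^{-1}Z_2\cR_{21})\,Z_1. \]
By (\ref{Z1}) this is the assertion for the entries of $Z$. Both $\Lambda^\pm$ are homomorphisms. \qed

\section{The label of a representation}
\label{label}

Let $\fA$ have a reflection matrix, and let $\pi$ be an irreducible representation on $H$. We often omit $\pi$ from formulas. An operator $Y\in B(H)$ is {\bf $q$-central with exponent $\chi$} if $Yf=q^{-(\chi,\mu)}fY$ for all $f\in\cA$ of weight $\mu$.

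\begin{lem}\label{central}
A nonzero $q$-central operator $Y$ is injective, and $Y=\ph(Y)|Y|$ for a scalar $\ph(Y)$. If two such operators commute up to a positive factor, the factor is $1$.
\end{lem}

\pf The kernel of $Y$ is invariant, so it is zero. Since $\cA$ is a $*$-algebra, $Y^*$ is $q$-central with the same exponent, and by functional calculus so is $|Y|$. The polar part of $Y$ therefore commutes with $\pi(\fA)$ and is a scalar. Finally, if $|Y||Y'|=\kappa|Y'||Y|$, taking adjoints gives $\kappa^2=1$. \qed

\begin{prop}\label{shape}
There is a unique $\theta\in W\tau$ such that, for all dominant $\lambda$,
\[ \pi(Z)v_\lambda\in\cD_\theta(\lambda)\otimes B(H)\qquad\text{and}\qquad D_\lambda:=\pi(Z_{\theta\lambda,\lambda})\ne0. \]
Moreover:

(1) $\theta^2=1$, and $D_\lambda$ is $q$-central with exponent $\lambda+\theta\lambda$;

(2) $\ph(D_{\lambda+\mu})=\ph(D_\lambda)\ph(D_\mu)$;

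(3) if $\xi,\eta$ have weights $\gamma,\nu$ and $\pi(Z_{\xi,\eta})$ is nonzero and $q$-central with exponent $\gamma+\nu$, then $\gamma=\theta\nu$.
\end{prop}

\pf For two entries as in (3), Lemma \ref{central} gives $(\gamma+\nu,\nu'-\gamma')=0=(\gamma'+\nu',\nu-\gamma)$. Hence
\begin{equation}\label{pair}
(\gamma,\gamma')=(\nu,\nu'),\qquad(\gamma,\nu')=(\nu,\gamma').
\end{equation}
Call a vector $\xi\in V_\lambda^\tau$ of weight $\gamma$ leading if $\pi(Z_{\xi,\lambda})\ne0$, while $\pi(Z_{x\xi,\lambda})=0$ for all $x\in\cU_\beta^+$ with $\beta>0$. Leading vectors exist because $Z$ is invertible. By Lemma \ref{inter}, $\pi(Z_{\xi,\lambda})$ is then $q$-central with exponent $\gamma+\lambda$.

By (\ref{pair}), $\gamma$ has the same length as $\lambda$, so it is extremal. Choose a leading weight for $\rho$ and write it as $\theta\rho$. For any leading weight $\gamma$ for $\lambda$ we get $(\theta^{-1}\gamma,\rho)=(\lambda,\rho)$, whence $\gamma=\theta\lambda$. The second equation of (\ref{pair}) shows that $\theta$ is symmetric, so $\theta^2=1$. The first then gives (3).

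The orthogonal complement of $\cD_\theta(\lambda)$ is stable under $\cU^+$ and contains no leading vector. So the corresponding entries vanish. The top component of (\ref{Z2}) gives $D_{\lambda+\mu}=q^{(\lambda,\mu-\theta\mu)}D_\lambda D_\mu$, which proves (2). \qed

\begin{dfn}{\em
The {\bf label} of $\pi$ is the point $n\in N_U(T)$ with involution $\theta$ and coordinates $n_\lambda=\ph(D_\lambda)$. We speak of the ascents and descents of $\pi$, and call $\pi$ open, according to its label.}
\end{dfn}

The label of $\pi*t$ is $n\cdot t$. If $\pi'\prec\pi$ is irreducible, its involution satisfies $\theta'\ge\theta$. If $\theta'=\theta$, the labels agree, because $\overline{n_\lambda}\,\pi'(Z_{\theta\lambda,\lambda})\ge0$.

\begin{thm}\label{main}
Let $\fA$ be a quantum homogeneous space of type I with a reflection matrix. The labels of its irreducible representations lie in a single symmetric space $X=x\cdot U$. The label is a $T$-equivariant bijection from the set of equivalence classes of irreducible representations of $\fA$ onto $X\cap N_U(T)$, and hence onto the set of symplectic leaves of $X$.
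\end{thm}

We give examples in Section \ref{examples}. The proof occupies Sections \ref{rankone} and \ref{proof}.

\section{Examples}
\label{examples}

\begin{exam}\label{qss}{\em
A {\bf $K$-matrix} is a natural family of invertible maps $\cK_V:V\to V^\tau$ satisfying (\ref{Z2}) and (\ref{Z3}). Put $Z=\bu^*\cK\bu$, and let $\fA_\cK\subset C(U_q)$ be the $C^*$-algebra generated by its entries. It is a quantum homogeneous space. The relation $\cR\bu_1\bu_2=\bu_2\bu_1\cR$ shows that $Z$ is a reflection matrix. A $C^*$-subalgebra of a type I algebra is of type I \cite[4.3.5]{di}, so Theorem \ref{main} applies. The space $X$ is the orbit of the label of the counit.

Starting from \cite{bk}, De Commer and Matassa \cite{dm} construct such a $\cK$ for every involution of $U$. Their normalization differs from ours by a scalar on each $V_\lambda$. Their $\cK$ is a triangular factor times the braid operator of the Satake diagram, and $X$ is the symmetric space of that diagram. Following them, we take $\fA_\cK$ as the {\bf quantum symmetric space}. See \cite{dm} for the comparison with the invariants of Letzter's coideal.}
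\end{exam}

\begin{exam}{\em
For $U=SU(2)$ and $x=\mathrm{diag}(i,-i)$, the space $X$ is a sphere and $\cN$ consists of the equator and the two poles. These label the circle of characters and the two infinite dimensional representations of a nonstandard Podle\'s sphere \cite{po}.}
\end{exam}

\begin{exam}{\em
Let $U=U_0\times U_0$, and let $\tau$ exchange the factors. Then $X\cong U_0$, all ascents are complex, and $\cN$ is the normalizer of the torus of $U_0$. This is Soibelman's parameter set.}
\end{exam}

\section{Reduction to rank one}
\label{rankone}

Throughout this section $\pi$ is irreducible, with label $n$ and involution $\theta$, and $\alpha$ is a simple root. Put $\vartheta=\theta$ if $\theta\alpha>0$, and let $\vartheta$ be the involution of $n^+$ otherwise. Then $\vartheta\le\theta$ and $\vartheta\alpha>0$. For dominant $\lambda$, let $C_\lambda\subset V_\lambda$ and $R_\lambda\subset V_\lambda^\tau$ be the $\alpha$-strings with top vectors $v_\lambda$ and $v_{\vartheta\lambda}$.

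\begin{lem}\label{block}
Let $\phi\prec\pi*\sigma*T$. Then $\phi(Z)$ maps $C_\lambda$ into $\cD_\vartheta(\lambda)$. If $\phi$ is irreducible, its involution is at least $\vartheta$. The {\bf block} $M=M^\lambda$ of $\phi(Z)$ with columns $C_\lambda$ and rows $R_\lambda$ satisfies
\begin{equation}\label{levi}
M\,\Lambda^+_{C_\lambda}(f)=\Lambda^-_{R_\lambda}(f)\,M,\qquad f\in\cA,
\end{equation}
where $\Lambda^\pm$ are now formed with the action of $L_q$. The block of $\phi*\sigma$ is $\sigma(\bu)^*M\sigma(\bu)$.
\end{lem}

\pf For $\lambda=\rho-\omega$, the vector $v_\lambda$ is fixed by $SU_p(2)$, and $\cD_\vartheta(\lambda)\supset\cD_\theta(\lambda)$ is stable under it. By (\ref{Z1}), $\phi(Z)v_\lambda$ lies in $\cD_\vartheta(\lambda)$. Since $\vartheta$ is minimal in its coset modulo $W_\lambda=\{1,s\}$, an irreducible $\phi$ has involution at least $\vartheta$. It follows that $\phi(Z)v_\lambda\in\cD_\vartheta(\lambda)$ for all $\lambda$ and all $\phi\prec\pi*\sigma*T$.

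Apply this to the representations $\phi*\sigma*t$, which is allowed by (S2). The entries of $\bu v_\lambda$ are linearly independent functions on $SU_p(2)$, so we get the first assertion.

The space $R_\lambda$ is the part of $\cD_\vartheta(\lambda)$ with weights in $\vartheta\lambda+\mathbb Z\alpha$. Raising terms of degree outside $\mathbb N\alpha$ kill $C_\lambda$, and the corresponding lowering terms map $\cD_\vartheta(\lambda)$ into $R_\lambda^\perp$. So Lemma \ref{inter} gives (\ref{levi}). The last assertion is (\ref{Z1}). \qed

If $\vartheta\alpha=\alpha$, the block $M^\omega$ is a $2\times2$ matrix, which we denote by $(m_{ij})$.

\begin{lem}\label{det}
(1) If $\theta\alpha<0$, then $Y=\pi(Z_{\theta s\omega,s\omega})$ is nonzero and $q$-central, with $\ph(Y)=n'$.

(2) Let $\vartheta\alpha=\alpha$. In any $\phi\prec\pi*\sigma*T$, the entries $m_{11}$ and $m_{22}$ commute, $m_{11}m_{12}=p^2m_{12}m_{11}$, and
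\begin{align}
\bd&=m_{22}m_{11}-p^{-2}m_{21}m_{12},\label{d1}\\
p^{-2}m_{21}m_{12}&=m_{12}m_{21}+(1-p^2)(m_{11}^2-\bd),\label{d2}
\end{align}
where $\bd=\kappa\,Z_{\vartheta(\omega+s\omega),\,\omega+s\omega}$. The real number $\kappa$ is nonzero, and its sign does not depend on $q\in(0,1]$.
\end{lem}

\pf The vector $\varsigma=v_\omega\otimes v_{s\omega}-p\,v_{s\omega}\otimes v_\omega$ generates the unique copy of $V_{\omega+s\omega}$ in $V_\omega\otimes V_\omega$. We take components of the identity $Z_1\cR Z_2\,\varsigma=\cR\,Z_{V_\omega\otimes V_\omega}\,\varsigma$.

(1) Put $\gamma_1=\theta s\omega$ and $\gamma_2=\theta\omega$, so that $\gamma_1>\gamma_2$ and $\pi(Z_{\gamma_1,\omega})=0$. The component at $v_{\gamma_1}\otimes v_{\gamma_2}$ of the left side is therefore $-p\,q^{-(s\omega,\gamma_2)}YD_\omega$. On the right side it is $D_{\omega+s\omega}$ times the coefficient of $v_{\gamma_1}\otimes v_{\gamma_2}$ in $\cR\varsigma'$, where $\varsigma'$ is the extremal vector of weight $\gamma_1+\gamma_2$ in the summand generated by $\varsigma$.

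This weight space of the tensor square is spanned by $v_{\gamma_1}\otimes v_{\gamma_2}$ and $v_{\gamma_2}\otimes v_{\gamma_1}$, because it is conjugate under $W$ to the one containing $\varsigma$. The braiding maps the first of these vectors to a multiple of the second, and it has $\varsigma'$ as an eigenvector. So $\varsigma'$ involves the second vector, and the coefficient above is nonzero for every $q\in(0,1]$.

Thus $YD_\omega=\kappa'D_{\omega+s\omega}$, where $\kappa'$ is real, continuous in $q$ and never zero. This shows that $Y$ is nonzero and $q$-central. The same computation for $q=1$ and $Z=n$ gives $n'n_\omega=\kappa'(1)\,n_{\omega+s\omega}$. Comparing phases proves (1).

(2) Take the component in $R_\omega\otimes R_\omega$. Only the $R$-matrix of $L$ contributes. The extremal vector of weight $\vartheta(\omega+s\omega)$ is a real multiple of the singlet of $R_\omega\otimes R_\omega$. We obtain $M_1RM_2\,\varsigma=\bd\,R\,\varsigma$, with $R$ the matrix (\ref{R}) and with $\kappa$ continuous in $q$ and never zero. The components $11$, $12$ and $21$ of this equation are $m_{11}m_{12}=p^2m_{12}m_{11}$,
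\[ m_{11}m_{22}-m_{12}m_{21}-(1-p^2)m_{11}^2=p^2\bd, \]
and (\ref{d1}). By (\ref{levi}), $m_{11}$ is $q$-central with exponent $\omega+\vartheta\omega$. So it commutes with $m_{22}$, which has weight $\omega-\vartheta\omega$. Subtracting gives (\ref{d2}). \qed

The next lemma describes the Podle\'s sphere inside Soibelman's representation, and is known \cite{po,kv}. Put $g_k=p^k(1-p^{2k+2})^{1/2}$.

\begin{lem}\label{podles}
Let $b>0$, $r\in\mathbb R$ and $|\eta|=1$. Let $J$ be the upper left entry of
$\sigma(\bu)^*\left(\begin{smallmatrix}0&\eta b\\\bar\eta b&r\end{smallmatrix}\right)\sigma(\bu)$.
Then $\ell^2=\ell^2_+\oplus\ell^2_-$, where $\ell^2_\pm$ are the positive and negative spectral subspaces of $J$. Both are infinite dimensional, and the four entries generate the von Neumann algebra $B(\ell^2_+)\oplus B(\ell^2_-)$.
\end{lem}

\pf The operator $J$ is a compact Jacobi matrix with diagonal $rp^{2k}$ and off-diagonal entries of modulus $bg_k$. Its eigenvalues are simple. It is indefinite, as its $2\times2$ principal minors show for large $k$. It is injective, since a solution of $J\xi=0$ satisfies $|\xi_{k-1}|\le(p+o(1))|\xi_{k+1}|+o(1)|\xi_k|$ and so cannot be bounded unless it is zero.

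The entries satisfy the relations of Lemma \ref{det}(2) with $\bd=-p^{-2}b^2$, and $p\,m_{11}+p^{-1}m_{22}=p^{-1}r$. So $m_{12}$ is injective and multiplies eigenvalues of $J$ by $p^2$, and $m_{12}m_{12}^*=b^2+rJ-J^2$. Hence every eigenvalue is either a root of this quadratic or $p^2$ times another eigenvalue. The eigenvalues thus form one positive and one negative geometric progression, and $m_{12}$ links consecutive terms of each. \qed

\begin{prop}\label{ascent}
Let $\alpha$ be an ascent of $\pi$. If it is complex, then $\pi^+=\pi*\sigma$ is irreducible with label $n^+$. If it is real, then $\pi*\sigma=\pi^+\oplus\pi^-$, where $\pi^\pm$ is irreducible and infinite dimensional with label $n^\pm$. In both cases, if $\pi_1$ and $\pi_2$ have label $n$ and $\pi_1^+\cong\pi_2^+$, then $\pi_1\cong\pi_2$.
\end{prop}

\pf We compute the commutant of $\phi*\sigma$, where $\phi$ is $\pi$ or $\pi_1\oplus\pi_2$. This gives both the irreducibility and the last assertion. We shall use the following remark. If $\sum[S,\phi(f_{(0)})]\otimes\sigma(f_{(1)})=0$ for all $f\in\cA$, then $S$ commutes with $\phi(\fA)$, because the counit factors through $\sigma$.

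\medskip
{\em Complex case.} Let $\lambda\ne\omega$ be a fundamental weight, and put $m=\langle\vartheta\lambda,\alpha^\vee\rangle$. Then $\theta\lambda=s\vartheta\lambda$, so $M^\lambda$ is a column whose only nonzero entry is the bottom one, $D_\lambda$. In $\phi*\sigma$ the top entry is $D_\lambda\otimes\sigma(c)^m$. If $m\ge1$, the next entry is a nonzero multiple of $D_\lambda\otimes\sigma(ac^{m-1})$, and its polar part is a scalar times $1\otimes(\text{backward shift})$. Some $\lambda$ has $m\ge1$, because $\vartheta\alpha$ is a positive root other than $\alpha$. So the commutant of $\phi*\sigma$ consists of operators $S\otimes1$. By the remark, it is $\phi(\fA)'\otimes1$.

Now consider $M^\omega$ in $\pi$. Its first column vanishes, since $\theta\omega\equiv\vartheta\omega-\vartheta\alpha$ modulo $\mathbb Z\alpha$. By (\ref{levi}), the highest nonzero entry of its second column satisfies the hypothesis of Proposition \ref{shape}(3). It is therefore the bottom entry $Y$. So in $\pi*\sigma$ the top left entry is $Y\otimes\sigma(c)^{m+1}$, where now $m=\langle\vartheta\omega,\alpha^\vee\rangle$. By Lemmas \ref{block} and \ref{det}(1), the label of $\pi*\sigma$ is $n^+$.

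\medskip
{\em Real case.} In $\pi$ we have $m_{11}=0$, $m_{12}=Y$ and $m_{21}=D_\omega$. The last two are $q$-central with exponent $\omega+\theta\omega$, so they commute with each other and with $m_{22}$. In $\pi*\sigma$, the top left entry $z$ is the Jacobi matrix with
\[ z_{kk}=p^{2k}m_{22},\qquad z_{k,k+1}=g_km_{21},\qquad z_{k+1,k}=g_km_{12}. \]
By (\ref{levi}) it is $q$-central. So it is normal, by Lemma \ref{central} applied to each irreducible representation weakly contained in $\pi*\sigma$. The entries $(k,k)$ and $(0,1)$ of $[z^*,z]=0$ read
\[ (g_k^2-g_{k-1}^2)\big(|m_{12}|^2-|m_{21}|^2\big)+p^{4k}[m_{22}^*,m_{22}]=0,\qquad m_{22}^*m_{21}=m_{22}m_{12}^*. \]
Dividing the first by $p^{2k}$ and letting $k\to\infty$ gives $|m_{12}|=|m_{21}|$. Hence, in $\phi$,
\[ M^\omega=\zeta\begin{pmatrix}0&\eta\,\mathbf b\\\bar\eta\,\mathbf b&\mathbf r\end{pmatrix}. \]
Here $\zeta^2=n'n_\omega$ and $\eta$ are scalars that depend only on $n$. The operators $\mathbf b$ and $\mathbf r$ are commuting and self-adjoint, and $\mathbf b$ is positive and injective.

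Let $\Pi_\pm$ be the positive and negative spectral projections of $\bar\zeta z$. They commute with $\phi*\sigma$, since $z$ is $q$-central. The elements $\bd$ and $p\,m_{11}+p^{-1}m_{22}$ are invariant under $SU_p(2)$. So an operator in the commutant of $\phi*\sigma$ commutes with $\mathbf b\otimes1$ and $\mathbf r\otimes1$. Decompose it over their joint spectrum. By Lemma \ref{podles}, it has the form
\[ (S_+\otimes1)\Pi_++(S_-\otimes1)\Pi_-, \]
where $S_\pm$ commute with $\mathbf b$ and $\mathbf r$. For $f\in\cA$ it follows that
\[ \Pi_+\sum[S_+,\phi(f_{(0)})]\otimes\sigma(f_{(1)})=0. \]
Write the sum as $\sum_jS_j\otimes\sigma(h_j)$, with polynomial functions $h_j$ such that the $\sigma(h_j)$ are linearly independent. A nonzero operator $\sigma(h)$ with $h$ polynomial is a band matrix whose outermost nonzero diagonals have only finitely many zeros. So its adjoint has finite dimensional kernel, and it cannot be annihilated on the left by a projection of infinite rank. Every fibre of $\Pi_+$ has infinite rank. Applying this fibrewise to the vectors $S_j\xi$ shows that all $S_j$ vanish. By the remark $S_+$ commutes with $\phi(\fA)$, and so does $S_-$.

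Thus the ranges of $\Pi_\pm$ carry irreducible representations $\pi^\pm$. On them $z$ has phase $\pm\zeta$, and the minors for the other fundamental weights are $D_\lambda\otimes1$. So the labels are $n^\pm$. \qed

\begin{cor}\label{symm}
Every label is symmetric, and lies in the $U$-orbit of the label of an open irreducible representation.
\end{cor}

\pf Repeated ascents lead to an open representation. For an open representation, (\ref{Z3}) gives $D_\lambda^*=z_0^\lambda D_{\tau\lambda}$, so $\tau(n)n$ is central. \qed

\begin{lem}\label{imag}
Let $\theta\alpha=\alpha$, and put $\zeta=\ph(m_{11})$. Then $m_{21}=\zeta^2m_{12}^*$. Moreover $\bd=\zeta^2|\bd|$ if $\alpha$ is compact, and $\bd=-\zeta^2|\bd|$ if $\alpha$ is noncompact.
\end{lem}

\pf The weights of the doublets $R_\omega$ and $C_\omega$ differ by $\beta=\theta\omega-\omega$, which is orthogonal to $\alpha$. For $f$ of weight $\mu$, (\ref{levi}) therefore reads
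\[ M\Lambda^+_{C_\omega}(f)=q^{-(\beta,\mu)}\Lambda^-_{C_\omega}(f)M. \]
Taking adjoints shows that $M^*$ satisfies the same equation, and hence so does $M-\zeta^2M^*$. The upper left entry of this matrix is zero, so its lower left entry $Y'$ is $q$-central. On the other hand $m_{11}Y'=p^{-2}Y'm_{11}$, by the $q$-centrality of $m_{11}$. Lemma \ref{central} gives $Y'=0$.

By Lemma \ref{det}(2), the phase of $\bd$ is the value of $\bd$ for $q=1$ and $Z=n$. In that case $M=\mathrm{diag}(\zeta,\pm\zeta)$, where $\pm1$ is the eigenvalue of $\Theta_n$ on $\mathfrak g_\alpha$. \qed

\begin{prop}\label{descent}
Let $\alpha$ be a descent of $\pi$. There are an irreducible $\pi'\prec\pi$ with ascent $\alpha$ and an element $t\in T$ such that $\pi\cong\pi'^{\pm}*t$ for one of the signs.
\end{prop}

\pf We first find a weight $\lambda$ and an injective operator $y$, which is an entry of $M^\lambda$ or the adjoint of one, such that $|D_\lambda|\,y=\kappa_0\,y\,|D_\lambda|$ with $0<\kappa_0<1$.

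If $\alpha$ is noncompact, take $\lambda=\omega$ and $y=m_{12}$. It is injective because (\ref{d2}) and Lemma \ref{imag} give $p^{-2}y^*y\ge(1-p^2)|\bd|$.

If $\theta\alpha\ne\alpha$, take a fundamental weight $\lambda\ne\omega$ with $(\theta\lambda,\alpha)>0$. Let $y_0=D_\lambda,y_1,\dots$ be the entries of the column $M^\lambda$. Then $|D_\lambda|\,y_1=q^{-(\theta\lambda,\alpha)}y_1|D_\lambda|$. Apply the second row of (\ref{levi}) to $f=y_1^*$. As $E_\alpha\triangleright y_1^*$ is a nonzero real multiple of $y_0^*$, we get
\[ \kappa_1y_1y_1^*-\kappa_2y_1^*y_1=\kappa_3\,y_0^*y_0,\qquad\kappa_1,\kappa_2>0,\quad\kappa_3\in\mathbb R\setminus\{0\}. \]
If $\kappa_3<0$, then $y_1$ is injective, and its powers contradict the boundedness of $D_\lambda$. So $\kappa_3>0$, and $y=y_1^*$ is injective.

\medskip
The polar part $S$ of $y$ is an isometry with $\|D_\lambda S^k\|\to0$. Let $\mathfrak J\subset\fA$ be the inverse image of the closed ideal $\overline{\pi(\fA)D_\lambda}$. Then $\|\pi(f)S^k\|\to0$ for $f\in\mathfrak J$. By (\ref{levi}) and continuity, the $L_q$-invariant elements of $\fA$ commute with $y$ and $y^*$, and hence with $S$. So an invariant $f\in\mathfrak J$ satisfies $\pi(f)=S^{*k}\pi(f)S^k\to0$, that is, $\pi(f)=0$.

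Let $\delta_L$ be the action of $L_q$, let $h_L$ be its Haar state, and let $\Phi:\fA\to(\fA/\mathfrak J)\otimes C(L_q)$ be induced by $\delta_L$. Suppose that $f\ge0$ and $\Phi(f)=0$. The average $(\id\otimes h_L)\delta_L(f)$ is an invariant element of $\mathfrak J$, so $\pi$ kills it. Since $h_L$ is faithful, $(\pi\otimes\id)\delta_L(f)=0$, and the counit gives $\pi(f)=0$. Thus $\pi$ factors through $\Phi(\fA)$.

By (E), $\pi$ is contained in $\pi'*\sigma'$, where $\pi'$ and $\sigma'$ are irreducible representations of $\fA/\mathfrak J$ and $C(L_q)$. We have $\pi'\prec\pi$ and $\pi'(Z_{\theta\lambda,\lambda})=0$, so the involution $\theta'$ of $\pi'$ is strictly greater than $\theta$. In particular $\sigma'$ is not a character, and $\sigma'=\sigma*t$. If $\theta'\alpha>0$, Lemma \ref{block} applied to $\pi'$ would give $\theta\ge\theta'$. So $\alpha$ is an ascent of $\pi'$, and Proposition \ref{ascent} applies. \qed

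\begin{prop}\label{compact}
If $\pi$ is open and $\alpha$ is compact, then $\pi*\sigma\prec\pi$.
\end{prop}

\pf Here $\theta\omega=\omega$, so $m_{11}$ and $\bd$ have exponents $2\omega$ and $2(\omega+s\omega)$. The spectral projection $\Pi$ of $|\bd|$ for $[\epsilon,\infty)$ commutes with all $m_{ij}$. By (\ref{d1}) and Lemma \ref{imag}, $\bar\zeta^2m_{22}m_{11}\ge|\bd|$. So $m_{11}$ is invertible on $\Pi H$.

For $f$ of weight $\mu$, the lower left entry of (\ref{levi}) is
\[ q^{(\omega,\mu)}m_{21}f-q^{-(s\omega,\mu)}f\,m_{21}=\kappa\,q^{-(\omega,\mu)}(E_\alpha\triangleright f)\,m_{11},\qquad\kappa\ne0. \]
The upper right entry is a similar formula for $F_\alpha$. On $\Pi f\Pi$, the factors $q^{(\omega,\mu)}$ and $q^{(s\omega,\mu)}$ are produced by conjugation with powers of $|m_{11}|$ and $|\bd|$. Hence for every $x\in U_p(\mathfrak{sl}_2)$ there is a bounded linear map $\Gamma_x$ on $B(\Pi H)$ with
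\[ \Pi\,(x\triangleright f)\,\Pi=\Gamma_x(\Pi f\Pi),\qquad f\in\cA. \]
Since $\Gamma_x$ is bounded for $x=K_\alpha^{-1}$, compression by $\Pi$ kills all highest weight vectors of large spin, and hence their isotypic components. On the remaining finitely many spins, the action of $SU_p(2)$ is given by $f\mapsto\sum_j(x_j\triangleright f)\otimes h_j$, a finite sum with fixed $x_j$ and $h_j$. Therefore
\[ (\Pi\otimes1)\,(\pi*\sigma)(f)\,(\Pi\otimes1)=\sum_j\Gamma_{x_j}(\Pi\pi(f)\Pi)\otimes\sigma(h_j) \]
for $f\in\cA$, and by continuity for $f\in\fA$. If $\pi(f)=0$, let $\epsilon\to0$ to get $(\pi*\sigma)(f)=0$. \qed

\section{Proof of Theorem \ref{main}}
\label{proof}

We first treat the open representations. The general case is then reduced to them by ascents.

\begin{lem}\label{step}
Let $\pi$ be open and irreducible, with label $n$. If $\alpha$ is noncompact, there is an open irreducible $\pi_\alpha\prec\pi*\sigma_\alpha*T$ with label in $[n\cdot\dot s]$ such that $\pi*\sigma_\alpha\prec(\pi\oplus\pi_\alpha)*T$. For every other simple root, $\pi*\sigma_\alpha\prec\pi*T$.
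\end{lem}

\pf The compact case is Proposition \ref{compact}. Otherwise $\alpha$ is a descent, and $\pi\cong\pi'^\pm*t$ with $\pi'\prec\pi$. By (S1) and (S2), $\pi*\sigma\prec\pi'*\sigma*T$. Now use Proposition \ref{ascent}, and in the noncompact case put $\pi_\alpha=\pi'^\mp*t$. \qed

\begin{lem}\label{open}
The labels of any two open irreducible representations lie in the same $U$-orbit. If the labels are equal, the representations are equivalent.
\end{lem}

\pf Let $\pi$ and $\pi'$ be the two representations, with labels $n$ and $n_1$. The map $(\pi\otimes\id)\delta$ is injective. Indeed, if it kills $f\ge0$, then the average of $f$ over $U_q$ is a scalar killed by $\pi$, so $f=0$. By (E) and (S1), there is a word with
\[ \pi'\prec\pi*\sigma_{\alpha_1}*\dots*\sigma_{\alpha_l}*T. \]
Choose it as short as possible. It is then reduced, since otherwise braid moves and (S2) would shorten it.

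Apply Lemma \ref{step} to each letter in turn. The right side is weakly contained in a finite sum of representations $\phi*T$, where each $\phi$ is obtained from $\pi$ by flips along a subword. As $\pi'$ is irreducible, $\pi'\prec\phi*T$ for one of them. By Lemma \ref{step}, $\phi$ is weakly contained in the product that corresponds to its subword. By minimality, the subword is the whole word.

By (E) we have $\pi'*t\prec\phi$ for some $t\in T$. Both are open, so their labels agree. Thus $[n_1]$ is obtained from $[n]$ by flips along a reduced word, which proves the first assertion.

Now let $n_1=n$. By Lemma \ref{flips}(2) the word is empty. So $\pi'*t\prec\pi$ and $n\cdot t=n$, which means $t\in T^\tau$. In $\pi'$, conjugation by the unitary $|D_\lambda|^{ir}$, with $r$ real, multiplies elements of weight $\mu$ by $q^{-ir(\lambda+\tau\lambda,\mu)}$. These automorphisms generate the action of the connected group $T^\tau$. Hence $\pi'*t\cong\pi'$ and $\pi'\prec\pi$. By symmetry the two kernels are equal. Since $\fA$ is of type I, $\pi'\cong\pi$. \qed

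\noindent{\bf Proof of Theorem \ref{main}.} By Corollary \ref{symm} and Lemma \ref{open}, all labels lie in a single symmetric space $X$. We have already noted that the label is $T$-equivariant.

We prove injectivity by induction on the length of the involution. The open case is Lemma \ref{open}. If $\pi_1$ and $\pi_2$ have the same label and it has an ascent, then $\pi_1^+\cong\pi_2^+$ by induction. Proposition \ref{ascent} gives $\pi_1\cong\pi_2$.

We prove surjectivity by the same induction. Some open point of $\cN$ is a label. By Lemmas \ref{step} and \ref{flips}(1), all open points are labels. Let $n\in\cN$ have an ascent $\alpha$. By induction $n^+$ is the label of some $\pi$, and $\alpha$ is a descent of $\pi$. Proposition \ref{descent} gives a representation $\pi'$ with label $n_1$ such that $[n_1^\pm]=[n^+]$. Then $[n_1]=[n]$, so a twist of $\pi'$ by $T$ has label $n$.

The statement about leaves follows from Proposition \ref{leaves}. \qed

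\section{The representations of quantum symmetric spaces}

We return to the algebras $\fA_\cK$ of Example \ref{qss}. For these the proof gives a construction of all irreducible representations.

\begin{cor}
Let $\fA_\cK$ be a quantum symmetric space, and let $x$ be the label of its counit.

(1) The $T$-orbits of irreducible representations correspond bijectively to the orbits of the real form $G_x$ on $G/B$.

(2) Up to a twist by $T$, every irreducible representation is obtained from the counit by a sequence of ascents. At a complex ascent one tensors with $\sigma_\alpha$. At a real ascent one tensors with $\sigma_\alpha$ and keeps the positive or the negative spectral subspace of one quantum minor, normalized to be self-adjoint.

(3) The finite dimensional irreducible representations are the twists of the counit by $T$.
\end{cor}

\pf Part (1) follows from Theorem \ref{main} and Proposition \ref{leaves}.

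By Propositions \ref{ascent} and \ref{descent}, a representation with a descent is infinite dimensional. So the counit has no descents. A class in $\cN$ without descents corresponds to a closed $G_x$-orbit on $G/B$ \cite{ma,rs}, and there is only one closed orbit \cite{wo}. By Theorem \ref{main}, the irreducible representations without descents are therefore the twists of the counit. This proves (3).

Starting from any irreducible representation, apply Proposition \ref{descent} until no descent is left. The process stops because the involution becomes longer at each step. By (S1), all the twists by $T$ can be moved to the end. This proves (2). \qed

\begin{thebibliography}{99}
\bibitem{bk} M. Balagovi\'c and S. Kolb, Universal K-matrix for quantum symmetric pairs, {\em J. Reine Angew. Math.} 747 (2019).
\bibitem{dc} K. De Commer, Representation theory of quantized enveloping algebras with interpolating real structure, {\em SIGMA} 9 (2013).
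\bibitem{dm} K. De Commer and M. Matassa, Quantum flag manifolds, quantum symmetric spaces and their associated universal K-matrices, {\em Adv. Math.} 366 (2020).
\bibitem{dmo} K. De Commer and S. T. Moore, Representation theory of the reflection equation algebra I: A quantization of Sylvester's law of inertia, preprint (2024).
\bibitem{di} J. Dixmier, {\em $C^*$-algebras}, North-Holland, 1977.
\bibitem{dr} V. G. Drinfeld, On Poisson homogeneous spaces of Poisson-Lie groups, {\em Theoret. and Math. Phys.} 95 (1993).
\bibitem{el} S. Evens and J.-H. Lu, On the variety of Lagrangian subalgebras I, {\em Ann. Sci. \'Ecole Norm. Sup.} 34 (2001).
\bibitem{fl} P. Foth and J.-H. Lu, A Poisson structure on compact symmetric spaces, {\em Comm. Math. Phys.} 251 (2004).
\bibitem{hl} E. Hawkins and G. Landi, Fredholm modules for quantum Euclidean spheres, {\em J. Geom. Phys.} 49 (2004).
\bibitem{jo} A. Joseph, {\em Quantum groups and their primitive ideals}, Springer, 1995.
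\bibitem{kv} H. T. Koelink and J. Verding, Spectral analysis and the Haar functional on the quantum $SU(2)$ group, {\em Comm. Math. Phys.} 177 (1996).
\bibitem{ks} L. I. Korogodski and Y. S. Soibelman, {\em Algebras of functions on quantum groups, Part I}, Amer. Math. Soc., 1998.
\bibitem{le} G. Letzter, Symmetric pairs for quantized enveloping algebras, {\em J. Algebra} 220 (1999).
\bibitem{lu} J.-H. Lu, Lie algebroids associated to Poisson actions, arXiv preprint, March 1995.
\bibitem{ma} T. Matsuki, The orbits of affine symmetric spaces under the action of minimal parabolic subgroups, {\em J. Math. Soc. Japan} 31 (1979).
\bibitem{nt} S. Neshveyev and L. Tuset, Quantized algebras of functions on homogeneous spaces with Poisson stabilizers, {\em Comm. Math. Phys.} 312 (2012).
\bibitem{po} P. Podle\'s, Quantum spheres, {\em Lett. Math. Phys.} 14 (1987).
\bibitem{rs} R. W. Richardson and T. A. Springer, The Bruhat order on symmetric varieties, {\em Geom. Dedicata} 35 (1990).
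\bibitem{so} Y. S. Soibelman, The algebra of functions on a compact quantum group, and its representations, {\em Leningrad Math. J.} 2 (1991).
\bibitem{sz} J. Song and W. Zhang, Quantum symmetric spaces at roots of 1, arXiv:2610.25624.
\bibitem{sd} J. V. Stokman and M. S. Dijkhuizen, Quantized flag manifolds and irreducible $*$-representations, {\em Comm. Math. Phys.} 203 (1999).
\bibitem{wo} J. A. Wolf, The action of a real semisimple group on a complex flag manifold I, {\em Bull. Amer. Math. Soc.} 75 (1969).
\bibitem{ya} M. Yakimov, On the spectra of quantum groups, arXiv:1106.3821.
\end{thebibliography}

\end{document}
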